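\documentclass[a4paper,11pt,leqno]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathbb{G}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dive}{div}

\newtheorem*{thmnonumber}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Problem}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{Sparsity of solutions for shape-constrained least squares problems with white-noise data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the least squares fit of a function with a one-signed $k$-th derivative, $k\geq2$, to a polynomial signal observed in white noise. For $k=2$ the fit is the second derivative of the \emph{invelope} of integrated Brownian motion, the process that describes the local limit of convex regression and of convex and log-concave density estimation. Although the data are infinite-dimensional, we prove that the fit is almost surely a spline with isolated knots, whose mean number per unit length is finite. This confirms a conjecture of Groeneboom, Jongbloed and Wellner and extends it to every $k$. The proof represents finite-dimensional approximations of the fit by extremal points and bounds the mean number of these independently of the dimension. We also solve the gap problem of Balabdaoui and Wellner, and deduce the limit law of the maximum likelihood and least squares estimators of a $k$-monotone density for all $k$.
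\end{abstract}

\section{Introduction}

A function can often be recovered from noisy observations without any tuning parameter, provided its shape is known. A model problem is
\begin{equation}\label{model}
\inf_f\ \frac12\int f^2\,dt-\int f\,dX\qquad\text{subject to }\ (-1)^kf^{(k)}\geq0\,,
\end{equation}
where $X$ is the observed process. The cases $k=1$ and $k=2$ correspond to monotone and convex estimation \cite{GJ}. Computed solutions are \emph{sparse}: they are splines with few knots, and the data choose the knots.

For finitely many observations, representer theorems account for this effect. Bredies and Carioni \cite{BC} and, independently, Boyer et al.\ \cite{Boyer} proved that a large class of convex problems admits a solution built from finitely many extremal points of the regularizer's ball. The argument of \cite{BC} removes the null space, maps the ball to the data space, applies Carath\'eodory's theorem there and lifts the extremal points back. The resulting bound is the dimension of the data. It says nothing when $X$ is a Brownian path.

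Yet the Brownian case is the one that governs large samples. Let $W$ be a two-sided standard Brownian motion, let $k\geq2$ and $\rho>0$, and set
\begin{equation}\label{Y}
Y(t)=\int_0^t\frac{(t-s)^{k-2}}{(k-2)!}\,W(s)\,ds+(-1)^k\frac{\rho\,t^{2k}}{(2k)!}\,.
\end{equation}
For $X=Y^{(k-1)}$ and $f=H^{(k)}$, the optimality conditions of \eqref{model} on the whole line read
\begin{equation}\label{inv}
H\geq Y\,,\qquad \mu:=(-1)^kH^{(2k)}\geq0\,,\qquad\int(H-Y)\,d\mu=0\,.
\end{equation}
We call the points of $\supp\mu$ \emph{knots}. For $k=2$ and $\rho=24$, Groeneboom, Jongbloed and Wellner \cite{GJWa} proved that \eqref{inv} determines a unique process $H$, which they named the \emph{invelope}. It gives the limit law of convex regression and convex density estimators \cite{GJWb} and of the log-concave maximum likelihood estimator \cite{BRW}. They conjectured that the points where $H$ touches $Y$ are isolated, so that $H$ is a cubic spline in the usual sense. To our knowledge this has remained open. The analogous fact for $k=1$ follows from Groeneboom's Markov description of the concave majorant of Brownian motion with parabolic drift \cite{G89,G11}, and no such description is known for $k\geq2$. Nor does the roughness of $Y$ decide the matter: integrated Brownian motion with parabolic drift touches its convex minorant on a set of dimension $1/2$ \cite{Sinai}.

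A second question asks whether the knots can be too far apart. Balabdaoui and Wellner \cite{BW07} reduced the pointwise limit theory for estimators of a $k$-monotone density to the \emph{gap problem}: successive knots near a fixed point should be at distance $O_p(n^{-1/(2k+1)})$. For $k=2$ this is known \cite{Mammen,GJWb}. For $k\geq3$ they derived it from a conjecture on Hermite interpolation by splines. That conjecture was disproved in \cite{BFW}, where a way around it is also suggested. We know of no complete proof for general $k$.

\medskip
In this paper we answer both questions. Theorem \ref{exist} shows that \eqref{inv} has a unique solution under a natural growth condition, and we call it the invelope of order $k$. Our main result is the following.

\begin{thmnonumber}[Theorem \ref{sparse}]
Let $k\geq2$. Almost surely the set $\{H=Y\}$ is locally finite and coincides with the set of knots. Thus on every bounded interval
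\[
H^{(k)}(t)=\psi(t)+\sum_{i=1}^p\gamma_i\,(\tau_i-t)_+^{k-1}
\]
with $p<\infty$, $\gamma_i>0$ and a polynomial $\psi$ of degree less than $k$. The mean number of knots per unit length is positive and finite.
\end{thmnonumber}

The proof starts from the mechanism of \cite{BC}. We pose the problem on a circle, where the extremal points of the constraint set correspond to Dirac masses, and keep only finitely many Fourier coefficients of the data. We then apply Carath\'eodory's theorem inside the \emph{face} on which the fitted vector lies. The dimension of this face is at most the divergence of the fitting map, and Stein's identity \cite{Stein} bounds the mean of the divergence uniformly in the number of coefficients. The use of Stein's identity to count the knots of a finite-dimensional fit is due to Meyer and Woodroofe \cite{MW}.

To pass from the circle to the line we need to know that distant data have little influence. We prove this by a cut-off inequality and an iteration over dyadic scales, in the manner of Caccioppoli and Campanato \cite{Gia}. The estimate is deterministic, so it also applies to empirical processes. This gives our second result.

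\begin{thmnonumber}[Theorem \ref{density}]
Let $k\geq2$, and let $g_n$ be the maximum likelihood or the least squares estimator of a bounded $k$-monotone density $g_0$ which is $C^k$ near $x_0$, with $g_0^{(k)}(x_0)\neq0$. Then any fixed number of knots on either side of $x_0$ lie within distance $O_p(n^{-1/(2k+1)})$ of $x_0$. Moreover, for $0\leq j<k$,
\[
n^{\frac{k-j}{2k+1}}\big(g_n^{(j)}(x_0)-g_0^{(j)}(x_0)\big)
\]
converges in law to an explicit multiple of $H^{(k+j)}(0)$.
\end{thmnonumber}

\section{Setting and preliminary results}

\subsection{The optimality system}

Fix an integer $k\geq2$ and $\Lambda\geq1$. In this section $C$ and $c$ denote positive constants that depend only on $k$ and $\Lambda$. Derivatives are distributional, and a number is called \emph{dyadic} if it belongs to $\{1,2,4,\dots\}$.

\begin{defi}[Solutions]\label{sol}
Let $I$ be an open interval. \emph{Data} on $I$ consist of measurable functions $\rho,m:I\to[\Lambda^{-1},\Lambda]$ and a locally bounded measurable function $N:I\to\R$. A \emph{solution} is a pair $(h,u)$ of continuous functions on $I$ such that
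\begin{enumerate}[label={\textup{[\textbf{S\arabic*}]}},leftmargin=3.2em]
\item\label{S1} $\mu:=(-1)^kh^{(k)}+\rho$ is a non-negative Radon measure,
\item\label{S2} $u^{(k)}=mh-N'$,
\item\label{S3} $u\geq0$ on $I$, and $u=0$ on $\supp\mu$.
\end{enumerate}
The points of $\supp\mu$ are the \emph{knots} of the solution.
\end{defi}

Here $h$ is the error of the fit, $u$ is the dual certificate and $N$ is the noise. Both $h$ and $u$ belong to $W^{k-1,\infty}_{\rm loc}(I)$. If $(-L,L)\subset I$, we put
\[
e(L)=\Big(L^{-2k-1}\int_{-L}^Lh^2\,dt\Big)^{1/2},\qquad\omega(L)=L^{-k-1}\osc_{(-L,L)}N\,.
\]
The rescaled pair $(L^{-k}h(L\,\cdot),L^{-2k}u(L\,\cdot))$ is a solution on $(-1,1)$ for the data $\rho(L\,\cdot)$, $m(L\,\cdot)$ and $L^{-k-1}N(L\,\cdot)$. Its values of $e(1)$ and $\omega(1)$ are $e(L)$ and $\omega(L)$. A solution on $\R$ is called \emph{tempered} if $e(L)\to0$ as $L\to\infty$. We write $J=[-3/4,3/4]$.

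\begin{lemma}\label{basic}
Let $h$ satisfy \ref{S1} on $(-1,1)$ and let $e=\|h\|_{L^2(-1,1)}<\infty$. Then:
\begin{enumerate}[label=\roman*)]
\item $\mu(J)+\|h\|_{W^{k-1,\infty}(J)}\leq C(1+e)$.
\item An open subinterval of $(-1,1)$ without knots has length at most $Ce^{2/(2k+1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\chi\in C_c^\infty(-1,1)$ we have $\int\chi\,d\mu=\int\chi\rho+\int\chi^{(k)}h$. A fixed $\chi\geq\mathbf 1_J$ gives $\mu(J)\leq C(1+e)$, and the same bound follows for the total variation of $h^{(k)}$ on $J$. Hence $h$ is on $J$ the sum of a polynomial of degree less than $k$ and a function whose $W^{k-1,\infty}$ norm is at most $C(1+e)$. The polynomial is controlled by its $L^2$ norm, which proves i).

For ii), let $\chi$ be a fixed non-negative bump, rescaled to a knot-free interval of length $l$. Then $cl\leq\int\chi\rho=-\int\chi^{(k)}h\leq Cl^{1/2-k}e$.
\end{proof}

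\subsection{A decay estimate}

If $h$ is small, the knots are dense by Lemma \ref{basic}, and so the certificate has many zeros. The next lemma turns these zeros into an improved bound for $h$. We state it in a form that also covers the difference of two solutions.

\begin{lemma}\label{cacc}
Let $m$ and $N$ be as in Definition \ref{sol} on $(-1,1)$, with $\omega=\osc N<\infty$. Let $g\in L^2(-1,1)$ and $v$ be continuous, and let $0<\ell\leq1/(2k)$. Suppose that
\begin{enumerate}[label=\alph*)]
\item $g^{(k)}$ is a Radon measure and $(-1)^kv\,g^{(k)}\leq0$,
\item $v^{(k)}=mg-N'$,
\item every open subinterval of $(-1,1)$ of length $\ell$ contains a zero of $v$.
\end{enumerate}
Then, with $\|g\|_2=\|g\|_{L^2(-1,1)}$,
\begin{align}
\|v\|_{W^{k-1,\infty}(J)}&\leq C\big(\ell^{1/2}\|g\|_2+\omega\big)\,,\label{vbound}\\
\int_{-1/2}^{1/2}g^2\,dt&\leq C\big(\ell^{1/2}\|g\|_2^2+\omega\|g\|_{W^{1,1}(J)}\big)\,.\label{gbound}
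\end{align}
\end{lemma}

\begin{proof}
Let $I$ be an open interval of length $k\ell$ centred at a point of $J$. It contains $k$ distinct zeros of $v\in C^{k-2}$. By Rolle's theorem each of $v,\dots,v^{(k-2)}$ has at least two zeros in $I$. In particular $v^{(k-1)}$ has mean zero on some subinterval of $I$. It is therefore bounded on $I$ by its essential oscillation, which by b) is at most $\Lambda(k\ell)^{1/2}\|g\|_2+\omega$. Integrating from the zeros of the lower derivatives gives \eqref{vbound}.

Fix $\eta\in C_c^\infty(-3/4,3/4)$ with $\eta\geq0$ and $\eta=1$ on $[-1/2,1/2]$. Since $g$ is locally Lipschitz, a) and mollification give
\[
0\geq(-1)^k\int\eta v\,dg^{(k)}=-\int(\eta v)^{(k-1)}g'\,dt\,.
\]
By Leibniz's rule $(\eta v)^{(k-1)}=\eta v^{(k-1)}+r$, where $r$ is Lipschitz, is supported in $J$ and satisfies $|r'|\leq C\|v\|_{W^{k-1,\infty}(J)}$. Testing b) with $\eta g$, we obtain
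\begin{align*}
0&\geq-\int v^{(k-1)}(\eta g)'+\int\big(\eta'v^{(k-1)}+r'\big)g\\
&=\int\eta mg^2+\int N(\eta g)'+\int\big(\eta'v^{(k-1)}+r'\big)g\,.
\end{align*}
We may subtract a constant from $N$, so the second integral in the last line is at most $C\omega\|g\|_{W^{1,1}(J)}$ in absolute value. Estimating the third by \eqref{vbound} yields \eqref{gbound}.
\end{proof}

\begin{prop}[Decay]\label{decay}
There exist $\delta_0,c_0\in(0,1)$, depending only on $k$ and $\Lambda$, with the following property. If $0<\delta\leq\delta_0$ and a solution on $(-L,L)$ satisfies $e(L)\leq\delta$ and $\omega(L)\leq c_0\delta^2$, then
\[
e(L/2)\leq\delta\qquad\text{and}\qquad\|u^{(j)}\|_{L^\infty(-L/2,L/2)}\leq CL^{2k-j}\quad(0\leq j<k)\,.
\]
\end{prop}

\begin{proof}
Rescale to $L=1$ and take $(g,v)=(h,u)$ in Lemma \ref{cacc}. Condition a) holds because $(-1)^ku\,h^{(k)}=u\mu-u\rho=-u\rho$. By Lemma \ref{basic} ii) and \ref{S3}, condition c) holds with $\ell=C\delta^{2/(2k+1)}$, and $\ell\leq1/(2k)$ if $\delta_0$ is small. The bound for $u$ follows from \eqref{vbound}. By Lemma \ref{basic} i) we have $\|h\|_{W^{1,1}(J)}\leq C$, so \eqref{gbound} gives
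\[
e(1/2)^2\leq C\big(\delta^{1/(2k+1)}+c_0\big)\delta^2\,.
\]
This is at most $\delta^2$ if $\delta_0$ and $c_0$ are small.
\end{proof}

\begin{prop}[Uniqueness]\label{unique}
Given data on $\R$, there is at most one tempered solution.
\end{prop}

\begin{proof}
Let $(h_1,u_1)$ and $(h_2,u_2)$ be tempered solutions, and put $g=h_1-h_2$ and $v=u_1-u_2$. Then $v^{(k)}=mg$ and $(-1)^kv\,g^{(k)}=-u_2\mu_1-u_1\mu_2\leq0$. Moreover $v\leq0$ on $\supp\mu_1$ and $v\geq0$ on $\supp\mu_2$. Hence $v$ has a zero in every interval that contains knots of both solutions.

By Lemma \ref{basic} ii), for any fixed small $\ell$ the pair $(g,v)$, rescaled from $(-L,L)$, satisfies the assumptions of Lemma \ref{cacc} with $\omega=0$ once $L$ is large. Choosing $\ell$ small enough, we see that $D(L)=L^{-2k-1}\int_{-L}^Lg^2$ satisfies $D(L/2)\leq D(L)$ for all large $L$. Since $D(L)\to0$, this forces $g=0$. Then $v$ is a polynomial with infinitely many zeros, so $v=0$.
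\end{proof}

\begin{prop}[Stability]\label{stable}
Let $L_n\to\infty$ be dyadic, and let $(h_n,u_n)$ be solutions on $(-L_n,L_n)$ for data $(\rho_n,m_n,N_n)$ that converge locally uniformly to $(\rho,m,N)$. Assume that $e_n(L_n)\to0$ and that, for some $M<\infty$,
\begin{equation}\label{oscbound}
\osc_{(-L,L)}N_n\leq ML\qquad\text{for all }n\text{ and all dyadic }L\leq L_n\,.
\end{equation}
Then the data $(\rho,m,N)$ admit a tempered solution $(h,u)$. Moreover $(h_n,u_n)\to(h,u)$ in $C^{k-2}_{\rm loc}$ and $\mu_n\to\mu$ vaguely. If $\mu(\{t\})=0$, both one-sided values of $h_n^{(k-1)}$ at $t$ converge to $h^{(k-1)}(t)$.
\end{prop}

\begin{proof}
Given $\delta\leq\delta_0$, choose a dyadic $R_\delta$ with $MR_\delta^{-k}\leq c_0\delta^2$. For large $n$ we have $e_n(L_n)\leq\delta$. Iterating Proposition \ref{decay} downwards from $L_n$, we get
\begin{equation}\label{allscales}
e_n(L)\leq\delta\qquad\text{for all dyadic }L\in[R_\delta,L_n]\,.
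\end{equation}
With $\delta=\delta_0$, Lemma \ref{basic} and Proposition \ref{decay} show that $h_n$ and $u_n$ are bounded in $W^{k-1,\infty}_{\rm loc}$ and that $\mu_n$ is locally bounded. So every subsequence has a further subsequence that converges in the stated sense.

Conditions \ref{S1} and \ref{S2} pass to the limit. So does \ref{S3}, since $\int\eta u\,d\mu=\lim\int\eta u_n\,d\mu_n=0$ for $\eta\in C_c(\R)$. The limit is tempered because \eqref{allscales} holds for every small $\delta$. By Proposition \ref{unique} the whole sequence converges.

Finally, the functions $(-1)^kh_n^{(k-2)}+\Lambda t^2/2$ are convex and converge locally uniformly. Their one-sided derivatives therefore converge wherever the limit is differentiable.
\end{proof}

\subsection{Existence of the invelope}\label{periodic}

In this subsection $m=1$ and $\rho>0$ is a constant, and we take $\Lambda=\max(\rho,1/\rho)$. Let $\mathscr N$ be the space of continuous functions $N:\R\to\R$ with $N(t)=o(|t|)$ as $|t|\to\infty$. It contains almost every Brownian path.

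For dyadic $L\geq2$ let $\T_L=\R/2L\mathbb Z$ and
\[
K_L=\Big\{h\in L^2(\T_L):\ \int h=0\,,\ \ \mu=(-1)^kh^{(k)}+\rho\geq0\Big\}\,.
\]
The map $\mu\mapsto h$ is an affine bijection from the non-negative measures of mass $2L\rho$ on $\T_L$ onto $K_L$. The Fourier coefficients of $h\in K_L$ satisfy
\begin{equation}\label{fourier}
|\hat h(j)|\leq\rho\,\Big(\frac{L}{\pi|j|}\Big)^k\qquad(j\neq0)\,.
\end{equation}
As $k\geq2$, the map is continuous from the weak topology into $H^1(\T_L)$. Consequently $K_L$ is compact in $H^1$ and in $L^2$. Its extremal points correspond to the measures $2L\rho\,\delta_x$, and they form a closed set.

For $N\in\mathscr N$ let $N_L$ be the continuous $2L$-periodic function given on $[-L,L]$ by
\[
N_L(t)=N(t)-t\,\frac{N(L)-N(-L)}{2L}\,,\qquad\text{and put}\qquad\langle N,h\rangle_L=-\int_{\T_L}h'N_L\,dt\,.
\]

\begin{pro}[Periodic problem]\label{perpro}
Minimize $\frac12\|h\|_{L^2(\T_L)}^2-\langle N,h\rangle_L$ among all $h\in K_L$.
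\end{pro}

By compactness and strict convexity there is a unique minimizer $h_L$, and it depends continuously on $N$.

\begin{lemma}[Optimality conditions]\label{opt}
There is a periodic $u_L$ such that $(h_L,u_L)$ is a solution for the data $(\rho,1,N_L)$. Moreover,
\begin{equation}\label{energy}
\|h_L\|^2_{L^2(\T_L)}\leq\langle N,h_L\rangle_L\leq C\sum_{i=-L}^{L-1}(1+o_i^2)\,,\qquad o_i=\osc_{[i-1,i+1]}N_L\,.
\end{equation}
\end{lemma}

\begin{proof}
Since $h_L$ has mean zero, there is a unique periodic $u_L$ with $u_L^{(k)}=h_L-N_L'$ and $\min u_L=0$. Let $\mu_L$ be the measure of $h_L$. For $\tilde h\in K_L$ with measure $\tilde\mu$, minimality gives
\begin{equation}\label{vi}
0\leq\int(\tilde h-h_L)h_L+\int(\tilde h-h_L)'N_L=\int u_L\,d(\tilde\mu-\mu_L)\,.
\end{equation}
Placing $\tilde\mu$ at a zero of $u_L$ yields $\int u_L\,d\mu_L=0$, which is \ref{S3}. The choice $\tilde h=0$ yields the first inequality in \eqref{energy}.

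Take a partition of unity $\zeta_i=\zeta(\cdot-i)$ on $\T_L$ with $\zeta\in C_c^\infty(-3/4,3/4)$. By Lemma \ref{basic} i),
\[
\Big|\int(\zeta_ih_L)'N_L\Big|\leq Co_i\big(1+\|h_L\|_{L^2(i-1,i+1)}\big)\,.
\]
Summing over $i$ and using Young's inequality, we find $\langle N,h_L\rangle_L\leq\frac12\|h_L\|^2+C\sum_i(1+o_i^2)$. Together with the first inequality this proves the second.
\end{proof}

\begin{thm}\label{exist}
For every $N\in\mathscr N$ the data $(\rho,1,N)$ admit a unique tempered solution $(h,u)$. It is a Borel function of $N$, and $\mu_L\to\mu$ vaguely as $L\to\infty$.
\end{thm}

\begin{proof}
We apply Proposition \ref{stable} to $(h_L,u_L)$. Since $N(t)=o(|t|)$, the functions $N_L$ converge locally uniformly to $N$ and satisfy \eqref{oscbound}. By \eqref{energy}, the value of $e(L)^2$ for $h_L$ is at most $CL^{-2k}(1+(\osc N_L)^2)$, which tends to zero. Uniqueness is Proposition \ref{unique}. The solution is Borel as a pointwise limit of continuous functions of $N$.
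\end{proof}

\begin{defi}[Invelope]
Let $(h,u)$ be the tempered solution for the data $(\rho,1,W)$, and let $Y$ be given by \eqref{Y}. The \emph{invelope of order $k$} is $H=Y+u$.
\end{defi}

\begin{rmk}\label{ident}
We have $H^{(k)}=h+(-1)^k\rho t^k/k!$, so \ref{S1}--\ref{S3} are exactly \eqref{inv}. By uniqueness, the solution commutes with translations of $N$ and does not change when a constant is added to $N$. Hence $(h,u,\mu)$ is stationary. Since $\mu$ has countably many atoms, stationarity gives $\mu(\{0\})=0$ almost surely.

For $k=2$ and $\rho=24$, Theorem 2.1 of \cite{GJWa} states that there is an almost surely unique continuous process $H\geq Y$ which has a convex second derivative, is three times differentiable at $0$, and satisfies $\int(H-Y)\,dH'''=0$. Our process has these properties, so it is the invelope of \cite{GJWa}.
\end{rmk}

\section{Abstract main result: sparsity with white-noise data}

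Let $\mathcal H$ be a real Hilbert space with orthonormal basis $(b_j)_{j\geq1}$. Let $K\subset\mathcal H$ be non-empty, closed and convex, and assume:
\begin{enumerate}[label={[\textbf{H\arabic*}]},start=0,leftmargin=3.2em]
\item\label{H0} The numbers $\kappa_j=\sup_{x\in K}|\langle x,b_j\rangle|$ are summable. In particular $K$ is compact.
\item\label{H1} The set $\Ext(K)$ of extremal points is closed.
\end{enumerate}
For $x\in K$ let $p(x)$ be the least number of extremal points of $K$ whose convex hull contains $x$, with $p(x)=\infty$ if no finite number suffices. The sets $\{p\leq q\}$ are compact, so $p$ is lower semi-continuous.

Define $\A_nx=(\langle x,b_j\rangle)_{j\leq n}$, and let $\Pi_n$ be the metric projection of $\R^n$ onto $\A_nK$. It is Lipschitz and hence differentiable almost everywhere. We first give a version of the representer theorem of \cite{BC} in which the bound depends on the data.

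\begin{lemma}\label{rep}
If $\Pi_n$ is differentiable at $z$, there is $x\in K$ with $\A_nx=\Pi_nz$ and
\[
p(x)\leq1+\dive\Pi_n(z)\,.
\]
\end{lemma}

\begin{proof}
Let $y=\Pi_nz$. Let $F$ be the face of $\A_nK$ that contains $y$ in its relative interior, and let $V$ be the linear space parallel to $F$. For $v\in V$ and small $|t|$ we have $y\pm tv\in F$, and therefore $z-y\perp v$. For every $y'\in\A_nK$ it follows that
\[
\big\langle(z+tv)-(y+tv),\,y'-(y+tv)\big\rangle=\langle z-y,y'-y\rangle\leq0\,.
\]
This means that $\Pi_n(z+tv)=y+tv$, so $D\Pi_n(z)$ is the identity on $V$. Since $\Pi_n$ is monotone, $\langle D\Pi_n(z)w,w\rangle\geq0$ for all $w$. Computing the trace in an orthonormal basis adapted to $V$, we get $\dive\Pi_n(z)\geq\dim V$.

By the theorems of Minkowski and Carath\'eodory, $y$ is a convex combination of at most $\dim V+1$ extremal points of $F$. These are extremal in $\A_nK$. For a compact convex set and a continuous linear map, every extremal point of the image is the image of an extremal point \cite[Lemma 3.2]{BC}. We lift each point in this way and let $x$ be the same convex combination of the lifts.
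\end{proof}

Let $\xi_1,\xi_2,\dots$ be independent standard normal variables. By \ref{H0} the sum $\sum_j|\xi_j|\kappa_j$ is integrable. So, almost surely, $\xi(x)=\sum_j\xi_j\langle x,b_j\rangle$ converges uniformly on $K$, and the functional $\Phi(x)=\frac12\|x\|^2-\xi(x)$ has a unique minimizer $\bar x$ in $K$.

\begin{thm}\label{abstract}
Almost surely $\bar x$ is a finite convex combination of extremal points of $K$, and
\[
\E\,p(\bar x)\leq1+\E\,\xi(\bar x)<\infty\,.
\]
\end{thm}

\begin{proof}
Let $z_n=(\xi_1,\dots,\xi_n)$. Almost surely $\Pi_n$ is differentiable at $z_n$ for every $n$. The point $x_n$ given by Lemma \ref{rep} minimizes $\Phi_n(x)=\frac12|\A_nx|^2-\langle z_n,\A_nx\rangle$ on $K$. On $K$ we have
\[
|\Phi_n-\Phi|\leq\sum_{j>n}\big(\kappa_j^2+|\xi_j|\kappa_j\big)\to0\,.
\]
By compactness and the uniqueness of $\bar x$, it follows that $x_n\to\bar x$. Lower semi-continuity of $p$ then gives
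\[
p(\bar x)\leq1+\liminf_n\dive\Pi_n(z_n)\,.
\]
Gaussian integration by parts for the bounded Lipschitz map $\Pi_n$ yields $\E\dive\Pi_n(z_n)=\E\langle z_n,\Pi_nz_n\rangle$. The variables $\langle z_n,\Pi_nz_n\rangle=\langle z_n,\A_nx_n\rangle$ converge to $\xi(\bar x)$ and are dominated by $\sum_j|\xi_j|\kappa_j$. Since $\dive\Pi_n\geq0$, Fatou's lemma completes the proof.
\end{proof}

\begin{rmk}
The theorems of \cite{BC,Boyer} hold for all data and give a bound of order $n$. Theorem \ref{abstract} holds only almost surely, and this restriction is necessary: in Problem \ref{perpro} with $N=0$ the minimizer is $h=0$, for which every point is a knot. The relation between the divergence of a projection and the dimension of a face is familiar from the theory of degrees of freedom \cite{MW,Kato,TT}. What we use is that this bound survives when the dimension of the data tends to infinity.
\end{rmk}

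\section{Applications to shape-constrained estimation}

\subsection{The knots of the invelope}

Constants in this subsection depend only on $k$ and $\rho$.

\begin{thm}\label{sparse}
Let $H$ be the invelope of order $k\geq2$ and let $S$ be its set of knots.
\begin{enumerate}[label=\roman*)]
\item There is $\lambda\in(0,\infty)$ such that $\E\,\#(S\cap(a,b))=\lambda(b-a)$ for all $a<b$. In particular, almost surely $S$ is locally finite and $H$ is a spline of degree $2k-1$ and class $C^{2k-2}$.
\item Almost surely $\{t:H(t)=Y(t)\}=S$.
\item For all $r>0$ we have $\Prob\big(S\cap(0,r)=\emptyset\big)\leq C\exp(-cr^{2k+1})$.
\end{enumerate}
\end{thm}

\begin{proof}
i) We apply Theorem \ref{abstract} to $K=K_L$ in the mean-zero subspace of $L^2(\T_L)$, with the real trigonometric basis $(b_j)$. Assumption \ref{H0} follows from \eqref{fourier}, and \ref{H1} was checked in Section \ref{periodic}. The variables
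\[
\xi_j=\langle W,b_j\rangle_L=\int_{-L}^Lb_j\,dW
\]
are independent and standard normal. The Fourier series of $h\in K_L$ converges in $H^1$, so $\xi(h)=\langle W,h\rangle_L$. Hence $\bar x=h_L$, and $p(h_L)$ is the number of points of $\supp\mu_L$ in $\T_L$. Since $\E o_i^2\leq C$ for all $i$ and $L$, Theorem \ref{abstract} and \eqref{energy} give
\[
\E\,\#\supp\mu_L\leq1+\E\langle W,h_L\rangle_L\leq CL\,.
\]
Both $K_L$ and the law of $\xi$ are invariant under rotations of $\T_L$, and thus so is the law of $\mu_L$. For $b-a\leq2L$ it follows that
\[
\E\,\#\big(\supp\mu_L\cap(a,b)\big)=\frac{b-a}{2L}\,\E\,\#\supp\mu_L\leq C(b-a)\,.
\]
The number of support points in an open interval is lower semi-continuous under vague convergence. By Theorem \ref{exist} and Fatou's lemma, $\E\,\#(S\cap(a,b))\leq C(b-a)$. By stationarity this mean equals $\lambda(b-a)$ for some finite $\lambda$. Since the solution is tempered, Lemma \ref{basic} ii) shows that $S$ is unbounded in both directions, so $\lambda>0$. The description of $H$ follows from $H^{(2k)}=(-1)^k\mu$.

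\smallskip
ii) We know that $S\subset\{u=0\}$. Let $I$ be an open interval with rational endpoints. Let $E_I$ be the Borel set of those $N\in\mathscr N$ whose tempered solution satisfies $\mu(I)=0$ and has a zero of $u$ in $I$. It suffices to prove $\Prob(W\in E_I)=0$.

Choose a smooth $\chi$ that is positive on $I$ and vanishes elsewhere. If $N\in E_I$ and $\theta>0$, then $(h,u+\theta\chi)$ is the tempered solution for the noise $N-\theta\chi^{(k-1)}$. Its certificate is positive on $I$, so this noise does not belong to $E_I$. Thus every line in the direction $\chi^{(k-1)}$ meets $E_I$ at most once. By Fubini's theorem,
\[
\Prob\big(W-\theta\chi^{(k-1)}\in E_I\big)=0\qquad\text{for almost every }\theta\,.
\]
Membership of $E_I$ depends only on the increments of the path. The Cameron--Martin theorem therefore gives $\Prob(W\in E_I)=0$.

\smallskip
iii) By Lemma \ref{basic} ii) we can fix $\delta\leq\delta_0$ such that $e(R)\leq\delta$ forces a knot in $(0,R)$. Let $R$ be dyadic and suppose that $\omega(L)\leq c_0\delta^2$ for all dyadic $L\geq R$. As $e(L)\leq\delta$ for large $L$, iterating Proposition \ref{decay} gives $e(R)\leq\delta$. By Brownian scaling,
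\[
\Prob\big(\omega(L)>c_0\delta^2\big)\leq C\exp(-cL^{2k+1})\,.
\]
Summing over dyadic $L\geq R$ proves the claim for dyadic $r$. The general case follows after changing the constants.
\end{proof}

For $k=2$, parts i) and ii) prove the conjecture of \cite{GJWa}.

\subsection{Estimators of a $k$-monotone density}

An integrable function $g$ on $(0,\infty)$ is \emph{$k$-monotone} if
\[
g(x)=\int\frac{(y-x)_+^{k-1}}{(k-1)!}\,d\nu(y)
\]
for a measure $\nu\geq0$. In that case $\nu=(-1)^kg^{(k)}$, and its support is the set of knots of $g$. Let $\G_n$ be the empirical distribution function of $n$ independent observations from a bounded $k$-monotone density $g_0$ with distribution function $G_0$. The maximum likelihood estimator (MLE) maximizes $\int\log g\,d\G_n$ over $k$-monotone densities. The least squares estimator (LSE) minimizes $\frac12\int g^2-\int g\,d\G_n$ over $k$-monotone functions.

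Let $g_n$ be either of them, and put $w_n=1/g_n$ for the MLE and $w_n=1$ for the LSE. We use two facts proved in \cite{BW10}.
\begin{enumerate}[label={[\textbf{F\arabic*}]},leftmargin=3.2em]
\item\label{F1} The estimator exists and has finitely many knots. The function
\[
U_n(y)=\int_0^y\frac{(y-x)^{k-1}}{(k-1)!}\,w_n(x)\big(g_n(x)\,dx-d\G_n(x)\big)\,,
\]
where $w_ng_n$ is read as $1$ for the MLE, is non-negative and vanishes at the knots.
\item\label{F2} For every $b>0$, $\sup_{x\geq b}|g_n(x)-g_0(x)|\to0$ in probability.
\end{enumerate}
The boundedness of $g_0$ serves only to quote these facts. Assume that $g_0$ is $C^k$ near $x_0>0$ and that $\rho_0:=(-1)^kg_0^{(k)}(x_0)>0$. This implies $\sigma^2:=g_0(x_0)>0$. Set
\[
s_n=n^{-1/(2k+1)}\,,\qquad a=(\sigma^2/\rho_0^2)^{1/(2k+1)}\,.
\]
Let $\tau_n^-\leq x_0<\tau_n^+$ be the knots of $g_n$ adjacent to $x_0$. Let $H$ be the invelope of order $k$ with $\rho=1$, and let $\tau^-<0<\tau^+$ be its knots adjacent to $0$. These exist by Theorem \ref{sparse} i), which also shows that $0$ is almost surely not a knot.

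\begin{thm}\label{density}
Let $k\geq2$. The following statements hold for both estimators.
\begin{enumerate}[label=\roman*)]
\item For every $q\in\mathbb N$ and $\varepsilon>0$ there is $R$ such that, for large $n$ and with probability at least $1-\varepsilon$, each of the intervals $(x_0-Rs_n,x_0)$ and $(x_0,x_0+Rs_n)$ contains at least $q$ knots of $g_n$.
\item Jointly in law, for $0\leq j<k$,
\[
\frac{g_n^{(j)}(x_0)-g_0^{(j)}(x_0)}{s_n^{k-j}}\ \longrightarrow\ \rho_0\,a^{k-j}H^{(k+j)}(0)\,,\qquad\frac{\tau_n^\pm-x_0}{s_n}\ \longrightarrow\ a\,\tau^\pm\,.
\]
For $j=k-1$ either one-sided derivative may be used.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $r\in(0,x_0)$ such that $g_0$ is $C^k$ on $I_0=[x_0-r,x_0+r]$ and both $g_0$ and $(-1)^kg_0^{(k)}$ are positive there. Put $\varepsilon_n=\sup_{I_0}|g_n-g_0|$, and let $L_n$ be the largest dyadic number with $s_nL_n\leq r$. Define
\begin{gather*}
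h_n(t)=s_n^{-k}(g_n-g_0)(x_0+s_nt)\,,\qquad u_n(t)=s_n^{-2k}U_n(x_0+s_nt)\,,\\
\rho_n(t)=(-1)^kg_0^{(k)}(x_0+s_nt)\,,\qquad m_n(t)=w_n(x_0+s_nt)\,,\\
B_n(t)=s_n^{-k-1}\big[(\G_n-G_0)(x_0+s_nt)-(\G_n-G_0)(x_0)\big]\,,\qquad N_n(t)=\int_0^tm_n\,dB_n\,.
\end{gather*}
Suppose that $\varepsilon_n\leq\frac12\min_{I_0}g_0$. Then $\rho_n$ and $m_n$ take values in $[\Lambda^{-1},\Lambda]$ on $(-L_n,L_n)$, for a deterministic $\Lambda$ independent of $n$. By \ref{F1}, the pair $(h_n,u_n)$ is a solution on this interval for the data $(\rho_n,m_n,N_n)$. Its knots are the rescaled knots of $g_n$, and
\begin{equation}\label{top}
e_n(L_n)\leq\sqrt2\,(s_nL_n)^{-k}\varepsilon_n\leq\sqrt2\,(2/r)^k\varepsilon_n\,.
\end{equation}
Since $m_n$ is continuous and monotone, integration by parts gives
\begin{equation}\label{noise}
|N_n(t)-m_n(0)B_n(t)|\leq2\,|m_n(t)-m_n(0)|\sup_{|t'|\leq|t|}|B_n(t')|\,.
\end{equation}

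We use two standard properties of the local empirical process, see \cite{KP}. First, $B_n$ converges in law to $\sigma W$, uniformly on compact sets. Second, $\E\sup_{|t|\leq L}|B_n(t)|\leq C'\sqrt L$ for $L\leq L_n$, where $C'$ depends only on $g_0$. Hence the variables
\[
\Xi_n=\sum_{L\leq L_n,\ L\text{ dyadic}}L^{-1}\sup_{|t|\leq L}|B_n(t)|
\]
have bounded means. By \ref{F2} and Prokhorov's theorem, every subsequence has a further one along which $(B_n,\Xi_n,\varepsilon_n)$ converges in law. By Skorokhod's theorem we may realize the samples on one probability space, keeping the law of each, so that this convergence is almost sure. It suffices to prove both assertions along such subsequences.

We now argue pathwise. We have $\varepsilon_n\to0$ and $\sup_n\Xi_n<\infty$. Locally uniformly, $\rho_n\to\rho_0$ and $m_n\to m$, where $m=\sigma^{-2}$ for the MLE and $m=1$ for the LSE. By \eqref{noise}, $N_n\to m\sigma W$ locally uniformly, and \eqref{oscbound} holds with $M=6\Lambda\sup_n\Xi_n$. In view of \eqref{top}, Proposition \ref{stable} applies.

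If $(h,u)$ is the limit, then $(h,u/m)$ is the tempered solution for the data $(\rho_0,1,\sigma W)$. Since $\rho_0^2a^{2k+1}=\sigma^2$, Brownian scaling and uniqueness allow us to write
\[
h(t)=\rho_0a^k\,\mathsf h(t/a)\,,\qquad u(t)=m\rho_0a^{2k}\,\mathsf u(t/a)\,,
\]
where $(\mathsf h,\mathsf u)$ is the tempered solution for $\rho=m=1$ driven by a standard Brownian motion. By Remark \ref{ident}, $\mathsf h^{(j)}(0)=H^{(k+j)}(0)$ for $j<k$, and $\mu(\{0\})=0$. Proposition \ref{stable} thus gives the first limit in ii).

Because $\mu_n\to\mu$ vaguely, every neighbourhood of a knot of the limit eventually contains a knot of $(h_n,u_n)$. The limit has infinitely many knots on each side of $0$, and i) follows. Conversely, $u_n\to u$ locally uniformly, so every limit of knots of $(h_n,u_n)$ is a zero of $u$. By Theorem \ref{sparse} ii) it is a knot of the limit. As $0$ is not a knot, the two knots adjacent to $0$ converge. This is the second limit in ii).
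\end{proof}

\begin{rmk}
Part i) solves the gap problem. The first limit in ii) is the one that \cite{BW07} obtained conditionally for $k\geq3$. There the limit process is normalized by $\rho=k!$ and singled out by a different condition at infinity; we use neither that condition nor the corresponding uniqueness statement. For $k=2$ the limit of the estimators is due to \cite{GJWb}, and the joint convergence of a convex estimator and its adjacent kinks was treated in \cite{DHS}.
\end{rmk}

\section{Conclusions and open problems}

A representation by finitely many extremal points can persist for infinite-dimensional data when the data are noisy. For the invelope of any order, this representation and the decay estimate together show that the knots have finite positive intensity and that long gaps are very unlikely.

Several questions remain. Our argument does not identify the intensity $\lambda$, whereas for $k=1$ the mean and variance of the number of vertices are known \cite{G11}. It also gives no higher moments for the number of knots in an interval. Finally, Theorem \ref{density} shows that the knots of a density estimator cluster around a locally finite set, but it does not bound the number of knots within one cluster. Such a bound would seem to require a substitute for Gaussian integration by parts that applies to the empirical process.

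\end{document}
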